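\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Wt}{W[\![t]\!]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
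\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Zilber--Pink in $Y(1)^4$]{Zilber--Pink for curves in $Y(1)^4$ avoiding supersingular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for a curve in $Y(1)^4$ with non-constant coordinates, provided that its reduction at one good prime has no point with four supersingular coordinates. We deduce the conjecture whenever the degree of the field of definition is not a power of $2$, and for almost all rational M\"obius translates of a given curve. No condition is imposed at the boundary.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the Zilber--Pink conjecture for a large class of curves in $Y(1)^4$, with no hypothesis on their boundary points, degrees, genus or symmetries. Recall that the special subvarieties of $Y(1)^n\cong\bA^n$ are the components of the loci cut out by conditions $x_i=b$, with $b$ a singular modulus, and $\Phi_N(x_i,x_l)=0$, with $\Phi_N$ a modular polynomial.

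\begin{conjecture}[Zilber--Pink for curves]\label{conj:ZP}
An irreducible curve $C\subset Y(1)^n$ which lies in no proper special subvariety has only finitely many points on special subvarieties of codimension at least $2$.
\end{conjecture}

The case $n=2$ is Andr\'e's theorem \cite{And98}. Habegger and Pila \cite{HP12} treated asymmetric curves, a condition on the degrees of the coordinates. The G-function method then gave the conjecture for curves whose closure in $(\bP^1)^n$ passes through a suitable boundary point \cite{DO,PapBeyond}. In this direction, Daw, Orr and Papas \cite[Thm.~1.3]{DOP} proved it for curves in $Y(1)^3$ meeting a modular curve in the boundary. Papas has since removed that hypothesis, so that Conjecture~\ref{conj:ZP} is known for $n=3$ \cite[Thm.~1.1]{Pap}.

A special subvariety of codimension $2$ involves at most four coordinates, so the general case reduces to $n=4$. Aslanyan, Dill, Eterovi\'c and Fowler \cite{ADEF} have settled the curves in $Y(1)^4$ which are not defined over $\Qbar$, and they identify those defined over $\Qbar$ as the remaining open case.\footnote{They also cite a preprint of OpenAI dated 11 December 2026, entitled \emph{Effective Zilber--Pink for mixed Shimura varieties}. We have not seen it, and we follow the later paper \cite{ADEF} for the status of the problem.}

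We call an irreducible curve \textbf{free} if it lies in no proper special subvariety and has no constant coordinate. We call a point $(x_1,x_2,x_3,x_4)$ \textbf{modular}, of \textbf{level} $(M,N)$, if no $x_i$ is a singular modulus and
\[ \Phi_M(x_1,x_2)=\Phi_N(x_3,x_4)=0. \]
Papas's theorem, applied to the projections to $Y(1)^3$, deals with all other unlikely intersections, up to permuting the coordinates. For free curves over $\Qbar$, what remains is therefore the following.

\begin{conjecture}\label{conj:four}
A free curve $C\subset Y(1)^4$ defined over $\Qbar$ has only finitely many modular points.
\end{conjecture}

By a \textbf{place} $v$ above $p$ we mean an embedding $\Qbar\to\bC_p$. A point of $C(\bC_p)$ is \textbf{supersingular at $v$} if all four of its coordinates are integral and reduce to supersingular $j$-invariants. In Section~\ref{sec:good} we define the \textbf{good} places of $C$ by explicit conditions on its reduction, and we show that every place above a sufficiently large prime is good. Our main result is this.

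\begin{theorem}\label{teo:main}
Let $C\subset Y(1)^4$ be a free curve defined over $\Qbar$. If there is one good place at which $C$ has no supersingular point, then Conjecture~\ref{conj:ZP} holds for $C$.
\end{theorem}

At a given place, the hypothesis is a finite computation; Example~\ref{ex} carries it out for a curve over $\bQ$. We verify it in general in two situations.

\begin{theorem}\label{teo:field}
Let $C\subset Y(1)^4$ be a free curve defined over $\Qbar$. Conjecture~\ref{conj:ZP} holds for $C$ if $\sigma^4C\neq C$ for some $\sigma\in\Gal(\Qbar/\bQ)$, and in particular if the degree of the field of definition of $C$ is not a power of $2$. If $C$ has no special point, it suffices that $\sigma^2C\neq C$ for some $\sigma$, that is, that $C$ is not defined over a compositum of quadratic fields.
\end{theorem}

The second situation includes curves over $\bQ$. For invertible $2\times2$ matrices $g,g'$, let $C_{g,g'}$ be the curve obtained from $C$ by applying the M\"obius transformation $g$ to $x_1,x_2$ and $g'$ to $x_3,x_4$. This preserves the genus, the degrees of the coordinates, and any symmetry within the two pairs.

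\begin{theorem}\label{teo:density}
Let $C\subset Y(1)^4$ be an irreducible curve over $\Qbar$ whose coordinates are distinct and non-constant. For a set of pairs of integer matrices $(g,g')$ of density $1$ in $\bZ^8$, the curve $C_{g,g'}$ is free and satisfies Conjecture~\ref{conj:ZP}.
\end{theorem}

For an arbitrary free curve we obtain finiteness under a restriction on supersingular reduction. It may be compared with \cite[Thm.~1.6]{DOP}, but it involves only one prime.

\begin{theorem}\label{teo:super}
Let $C\subset Y(1)^4$ be a free curve defined over a number field $K$, let $v$ be a good place and let $\epsilon>0$. For all but finitely many modular points $s\in C$, at most $[K(s):K]^\epsilon$ of the conjugates of $s$ over $K$ fail to be supersingular at $v$.
\end{theorem}

\begin{remark}
We do not prove Conjecture~\ref{conj:four} in full. By Theorem~\ref{teo:main}, a counterexample would have a supersingular point at every place above every large prime. We expect that no free curve has this property, but we cannot exclude it for every curve over $\bQ$. For $n>4$, our results give Conjecture~\ref{conj:ZP} for each free curve whose projections to $Y(1)^4$ all satisfy their hypotheses.
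\end{remark}

These theorems follow from two estimates, in which $d(M)$ denotes the number of divisors of $M$.

\begin{theorem}\label{teo:count}
Let $C\subset Y(1)^4$ be a free curve over $\Qbar$ and let $v$ be a good place. There is a constant $c_1$ such that, for all $M$ and $N$, at most $c_1(d(M)+d(N))$ modular points of $C$ of level $(M,N)$ fail to be supersingular at $v$.
\end{theorem}

\begin{theorem}\label{teo:level}
Let $C\subset Y(1)^4$ be a free curve over $\Qbar$. There is a constant $c_2$ such that, for every modular point $s\in C$ of level $(M,N)$, each of $M$ and $N$ is the product of at most $c_2$ primes and an integer not exceeding $c_2[\bQ(s):\bQ]^{c_2}$. In particular, $d(M)+d(N)\ll_\epsilon[\bQ(s):\bQ]^\epsilon$ for every $\epsilon>0$.
\end{theorem}

\subsection*{Ideas of the proof}

We use neither G-functions nor o-minimal point counting. The conjugates of a modular point all have the same level. So, in the absence of supersingular points, Theorems \ref{teo:count} and~\ref{teo:level} together bound its degree. Finiteness then follows from a theorem of Cadoret and Tamagawa \cite{CT}, which is ineffective.

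For Theorem~\ref{teo:count}, we write an isogeny as a multiplicative relation between Serre--Tate parameters. Two such relations, read modulo $p^2$, confine the modular points to finitely many residue discs. This step adapts the method of Raynaud, Coleman and Buium for Manin--Mumford \cite{Ray,Col,Bui}. Dogra \cite{Dog} and Dogra--Pandit \cite{DP} extended that method to Zilber--Pink for curves in tori and abelian varieties, and Buium and Poonen \cite{BP} applied related ideas to modular curves. In a fixed ordinary disc, the reduced curves admit only $O(d(M))$ isogenies of degree $M$. Discs where exactly one pair is supersingular need a separate argument to bound the ramification.

For Theorem~\ref{teo:level}, we may assume that $s$ has small degree. As in \cite{HP12}, isogeny estimates then force its height to be large. Each divisor of $M$ gives an intermediate elliptic curve of almost the same height. Comparing these heights, in the spirit of Runge's method \cite{BiPa}, we find that many divisors would produce conjugates of $s$ approaching the boundary at many different rates. The second isogeny allows only boundedly many rates.

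\subsection*{Structure of the paper}

Section~\ref{sec:prelim} contains background and the definition of good places. Sections \ref{sec:local} and~\ref{sec:level} prove Theorems \ref{teo:count} and~\ref{teo:level}. Section~\ref{sec:deduce} deduces Theorems \ref{teo:main}--\ref{teo:super}. The appendix records a variant of Serre's theorem on supersingular primes.

\section{Preliminaries}\label{sec:prelim}

Throughout, $C\subset Y(1)^4$ is a free curve over $\Qbar$. Implied constants may depend on $C$ and on a fixed place $v$.

\subsection{Notation}

We write $h$ for the absolute logarithmic height, $\varphi$ for Euler's function, and $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)$. Given an odd prime $p$, we put $k=\overline{\bF}_p$, $W=W(k)\subset\bC_p$ and $K_0=W[1/p]$. The Frobenius automorphism of $W$ is $\Fr$, and $\delta a=(\Fr a-a^p)/p$.

\subsection{Legendre covers}

A \textbf{Legendre cover} of $C$ is a smooth projective irreducible curve $X$ with rational functions $\lambda_1,\dots,\lambda_4$ such that the $j$-invariants $j_i$ of
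\[ E_i: y^2=x(x-1)(x-\lambda_i) \]
define a dominant map to $C$. One exists over a number field. Its \textbf{cusps} are the points where some $\lambda_i$ equals $0$, $1$ or $\infty$. Their complement $X^\circ$ maps onto $C$, and we call a point of $X^\circ$ modular if its image is. Locally on $X^\circ(\bC)$ we write $j_i=j(\tau_i)$, with $\tau_i$ holomorphic.

\begin{lemma}\label{lem:monodromy}
The monodromy group of $E_1\times\dots\times E_4$ over $X^\circ(\bC)$ is Zariski dense in $\SL_2^4$. The functions $\tau_1,\dots,\tau_4$ are algebraically independent over $\bC$.
\end{lemma}

\begin{proof}
Since $C$ lies in no proper special subvariety, the derived group of the generic Mumford--Tate group is $\SL_2^4$. The connected algebraic monodromy group is normal in it \cite[Thm.~1]{And92}, and projects non-trivially to each factor because the $j_i$ are non-constant. This proves the first claim. By analytic continuation, a polynomial relation between the $\tau_i$ would hold on a monodromy orbit, which is Zariski dense in $(\bP^1)^4$.
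\end{proof}

The lemma and its proof apply equally to free curves over $\bC$.

\subsection{Points of bounded degree}

Let $\rho$ be an $\ell$-adic representation of the fundamental group of a smooth geometrically connected curve over a number field. Suppose that the image of the geometric fundamental group has perfect Lie algebra. By \cite[Thm.~1.1]{CT}, there are only finitely many closed points of any given degree whose Galois image is not open in the image of $\rho$.

\begin{lemma}\label{lem:CT}
For each $D$, the curve $C$ has only finitely many modular points of degree at most $D$.
\end{lemma}

\begin{proof}
Take $\rho=\bigoplus_iT_\ell E_i$ on $X^\circ$. By Lemma~\ref{lem:monodromy}, the Lie algebra of the geometric image is an ideal of $\mathfrak{sl}_2(\bQ_\ell)^4$ with non-zero projections, so it is the whole algebra. At a modular point, an open subgroup of the Galois image has equal traces on the first two summands. Hence that image is not open.
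\end{proof}

\subsection{Differential equations}

The periods of the Legendre family satisfy
\begin{equation}\label{eq:hyp}
\lambda(1-\lambda)\frac{d^2Y}{d\lambda^2}+(1-2\lambda)\frac{dY}{d\lambda}-\frac14Y=0.
\end{equation}
Let $t$ be a function on $X$ with $dt\neq0$, and let a prime denote $d/dt$. Write the pullback of \eqref{eq:hyp} under $\lambda_i$ as $Y''+A_iY'+B_iY=0$, and put
\[ I_i=B_i-A_i'/2-A_i^2/4. \]
The ratios of independent solutions of this pullback are the same as those of $Y''+I_iY=0$. They are the functions with Schwarzian derivative $2I_i$. Thus $I_i=I_l$ if and only if $\tau_l$ is a M\"obius transform of $\tau_i$. By Lemma~\ref{lem:monodromy}, the $I_i$ are distinct.

For odd $p$, let
\[ H(\lambda)=\sum_n\binom{(p-1)/2}{n}^2\lambda^n\in\bF_p[\lambda]. \]
Its roots are the supersingular values of $\lambda$. They are simple and different from $0$ and $1$, and $H$ satisfies \eqref{eq:hyp} modulo $p$ \cite[V.4]{Sil}.

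\subsection{Good places}\label{sec:good}

\begin{definition}
A place above an odd prime $p$ is \textbf{good} for $C$ if some Legendre cover of $C$ over $\bC_p$ satisfies the following.
\begin{itemize}
\item[(G1)] It has a smooth projective model $\cX$ over $W$ on which the $\lambda_i$ are finite $W$-morphisms to $\bP^1$.
\item[(G2)] Distinct cusps have distinct reductions.
\item[(G3)] On the special fibre $\cX_k$, each $\lambda_i$ is separable and, for $i\neq l$, the function $H(\lambda_i)/H(\lambda_l)$ is not a $\frac{p-1}{2}$-th power.
\end{itemize}
\end{definition}

At a good place, $C$ has a supersingular point if and only if the four functions $H(\lambda_i)$ have a common zero on $\cX_k$.

\begin{lemma}\label{lem:good}
Assume (G1), and let $p$ be large in terms of the genus of $X$ and the degrees of the $\lambda_i$. If the $I_i$, formed with $t=\lambda_1$, are distinct on $\cX_k$, then (G3) holds. Consequently, every place above a sufficiently large prime is good for $C$.
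\end{lemma}

\begin{proof}
We work on $\cX_k$, and ``bounded'' means bounded in terms of the genus and the degrees. We may assume that $\deg\lambda_i<(p-1)/2$, so the $\lambda_i$ are separable. Put $H_i=H(\lambda_i)$ and suppose that $r=H_i/H_l$ is a $\frac{p-1}{2}$-th power.

The poles of $H_i$ and $H_l$ have order divisible by $(p-1)/2$, and their zeros have smaller order. So they have the same divisor of zeros, and the divisor of $r$ is supported on the cusps. Hence $\rho=r'/r$ has bounded degree. Substituting $H_i=rH_l$ in the differential equation for $H_i$, and subtracting the one for $H_l$, gives
\[ (2\rho+A_i-A_l)H_l'+(\rho'+\rho^2+A_i\rho+B_i-B_l)H_l=0. \]
Both coefficients have bounded degree, whereas $H_l'/H_l$ has at least $(p-1)/2-O(1)$ poles. So both coefficients vanish. This gives $I_i=I_l$, a contradiction.

For the last assertion, spread out a Legendre cover defined over a number field.
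\end{proof}

\begin{example}\label{ex}
Let $X$ be the curve $a^6+b^6=3$, and put
\[ (\lambda_1,\lambda_2,\lambda_3,\lambda_4)=\Bigl(\frac{2a}{a+1},\ \frac{2b}{b+1},\ \frac{2a-4}{5-a},\ \frac{2b-4}{5-b}\Bigr). \]
Its image $C$ is defined over $\bQ$, has four coordinates of equal degree, and is stable under the permutation $(12)(34)$. It is free, since the $j_i$ have disjoint sets of poles.

Take $p=7$. The cusps are the points where $a$ or $b$ lies in $\{-1,0,1,2,3,5\}$. The equation has no solution in $\bF_7^2$, and $a$ and $b$ are unramified over $\bF_7$, so (G2) holds. The roots of $H$ are $-1,2,4$. Thus $H(\lambda_1)$ vanishes where $a\in\{2,5,\infty\}$ and $H(\lambda_3)$ vanishes where $a\in\{0,4,6\}$, and similarly for $\lambda_2$, $\lambda_4$ and $b$. Each $H(\lambda_i)$ has a simple zero which is not a zero of the other three, so (G3) holds. There is no common zero. By Theorem~\ref{teo:main}, Conjecture~\ref{conj:ZP} holds for $C$.
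\end{example}

\section{Relations in residue discs}\label{sec:local}

In this section we prove Theorem~\ref{teo:count}. Fix a good place and a model $\cX$.

\subsection{Multiplicative parameters}

For $z\in\cX(k)$, let $D_z\subset\cX(\bC_p)$ be its residue disc. Choose a rational function $t$ identifying the completed local ring at $z$ with $\Wt$, and let $\fm=(p,t)$. If $D_z$ contains a cusp, then that cusp is unique, hence defined over $W$, and we take $t$ to vanish there.

Each $E_i$ has ordinary, supersingular or potentially multiplicative reduction on $D_z$. In the first case it has a Serre--Tate parameter $q_i\in1+\fm$. In the last case it has a Tate parameter $q_i$, which lies in $t^{\nu_i}\Wt^\times$ for some $\nu_i>0$ by (G2). If $D_z$ contains a modular point, then $E_1$ and $E_2$ have the same type, and so do $E_3$ and $E_4$.

We use the following facts from \cite[Thms.~2.1 and~3.7.1, \S4]{KatzST} and \cite[Ch.~3, A1.3]{KatzMF}. They hold with $k$ replaced by any algebraically closed field of characteristic $p$.
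\begin{itemize}
\item[(S1)] An isogeny of ordinary curves over $k$ determines non-zero $\alpha,\beta\in\bZ_p$ such that it lifts to a pair of deformations if and only if their parameters satisfy $q_1^\alpha=q_2^\beta$.
\item[(S2)] On an ordinary disc of the $\lambda$-line, $\log q$ is a ratio of independent solutions of \eqref{eq:hyp}.
\item[(S3)] For both kinds of parameter, $\vartheta=d\log q/d\lambda$ satisfies
\[ \vartheta^{p-1}\equiv H(\lambda)^2\bigl(\lambda(1-\lambda)\bigr)^{1-p}\pmod p. \]
\item[(S4)] Division by the canonical subgroup defines a Frobenius lift $\lambda\mapsto\lambda^p+pc(\lambda)$ on the ordinary locus, under which $q$ is raised to the $p$-th power. Modulo $p$, the function $c$ is rational over $\bF_p$ and regular on that locus.
\end{itemize}
Formula (S3) expresses that $d\log q$ is the Kodaira--Spencer image of the square of a differential with Hasse invariant $1$. By (S4), the canonical lift $\lambda_0$, at which $q=1$, satisfies $\delta\lambda_0=c(\lambda_0)$. Differentiating (S4) gives
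\begin{equation}\label{eq:c}
\vartheta^p\,(\lambda^{p-1}+dc/d\lambda)\equiv\vartheta\pmod p.
\end{equation}

By (S3), the reduction of $q_i'/q_i$ is a solution of
\begin{equation}\label{eq:kummer}
w_i^{p-1}=H(\lambda_i)^2\Bigl(\frac{\lambda_i'}{\lambda_i(1-\lambda_i)}\Bigr)^{p-1}.
\end{equation}

\begin{lemma}\label{lem:indep}
Any solutions $w_1,\dots,w_4$ of \eqref{eq:kummer} in an extension of $k(\cX_k)$ are linearly independent over $\bF_p$.
\end{lemma}

\begin{proof}
They are non-zero and generate a Kummer extension, whose Galois group acts on each $w_i$ by a character. By (G3), no ratio $w_i/w_l$ with $i\ne l$ lies in $k(\cX_k)$. So the four characters are distinct.
\end{proof}

Let $\tilde X\to\cX_k$ be the cover obtained by adjoining the $w_i$. For $a\in\bF_p^4$, put $w_a=\sum a_iw_i$. The set of differentials $w_a\,dt$ on $\tilde X$ does not depend on $t$.

\subsection{Constructing relations}

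By a \textbf{monomial} on $D_z$ we mean an element $u\in1+\fm$ with $d\log u=\sum a_i\,d\log q_i$, where $a\in\bZ_p^4\setminus p\bZ_p^4$ and $a_i=0$ whenever $E_i$ is supersingular.

\begin{lemma}\label{lem:m}
There is an integer $m(z)$ such that each monomial takes each value at most $m(z)$ times on $D_z$. For all but finitely many $z$ we may take $m(z)=1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:indep}, $d\log u$ reduces to one of finitely many non-zero differentials $w_a\,dt$. So the order of $u-1$ modulo $p$ is bounded, and it equals $1$ for all but finitely many $z$. Now apply Weierstrass preparation.
\end{proof}

\begin{lemma}\label{lem:relation}
Suppose that $E_1$ and $E_2$ are not supersingular on $D_z$. For each $M$ there is a set of $O_z(d(M))$ monomials, with $a_3=a_4=0$, such that at every modular point of $D_z$ of level $(M,N)$, one of them takes a value in $\mu_{p^\infty}$. In the ordinary case they have the form $q_1^{a_1}q_2^{a_2}$. The same holds for $E_3$, $E_4$ and $N$.
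\end{lemma}

\begin{proof}
In the ordinary case, the isogeny at a modular point reduces to an isogeny $E_{1,z}\to E_{2,z}$ of degree $M$. Compose it with a fixed isogeny in the other direction, of degree $M_0$. We get an integer of norm $MM_0$ in a fixed imaginary quadratic field, so there are at most $6d(M_0)d(M)$ possibilities. For each, take the exponents $(\alpha,-\beta)$ from (S1) and divide them by their largest common power of $p$.

In the multiplicative case, an isogeny at $s$ gives $q_1(s)^\alpha=q_2(s)^\beta$ for positive integers $\alpha,\beta$, and then $\alpha\nu_1=\beta\nu_2$. With $(a_1,a_2)=(\nu_2,-\nu_1)/\gcd(\nu_1,\nu_2)$, the value of the unit $q_1^{a_1}q_2^{a_2}$ at $s$ is a root of unity. Multiply this unit by a root of unity of order prime to $p$ to bring it into $1+\fm$.
\end{proof}

\begin{lemma}\label{lem:degree}
If no $E_i$ is supersingular on $D_z$, then every modular point $s\in D_z$ has degree at most $m(z)$ over $K_0$.
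\end{lemma}

\begin{proof}
Lemma~\ref{lem:relation} gives monomials $u$ and $\tilde u$, one for each pair, whose values at $s$ lie in $\mu_{p^\infty}$. After exchanging them if necessary, $\tilde u(s)=u(s)^n$ for some $n\in\bZ$. The monomial $\tilde uu^{-n}$ then takes the value $1$ at every conjugate of $s$.
\end{proof}

\subsection{Constraining the residue discs}

\begin{proposition}\label{prop:discs}
Only finitely many residue discs contain a modular point.
\end{proposition}

\begin{proof}
In this proof, $t$ is an \'etale coordinate on an affine open $\cU\subset\cX$ meeting $\cX_k$. Shrink $\cU$ so that the $\lambda_i$ are regular on it and so that, over $\cU_k$, the $E_i$ are ordinary, $\tilde X$ is \'etale, the $w_a$ with $a\neq0$ are units, and $m(z)=1$.

Let $s$ be a modular point reducing to $z\in\cU(k)$. By Lemma~\ref{lem:degree}, $s\in\cU(W)$. Since $W$ contains no non-trivial $p$-power root of unity, Lemma~\ref{lem:relation} gives
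\begin{equation}\label{eq:logs}
\sum a_i\log q_i(s)=\sum b_i\log q_i(s)=0,
\end{equation}
with $a,b\in\bZ_p^4$ linearly independent modulo $p$.

Let $F$ be the Frobenius lift on the $p$-adic completion of $\cO(\cU)$ which extends $\Fr$ and sends $t$ to $t^p$. Write $F(\lambda_i)=\lambda_i^p+p\beta_i$. Differentiation and Taylor expansion give, modulo $p$,
\[ \beta_i'\equiv t^{p-1}(\lambda_i')^p-\lambda_i^{p-1}\lambda_i',\qquad
\delta(\lambda_i(s))\equiv\beta_i(s)+\lambda_i'(s)^p\,\delta(t(s)). \]
Now write $\lambda_i(s)=\lambda_0+py$, with $\lambda_0$ the canonical lift. Then $\delta(\lambda_i(s))\equiv c(\lambda_0)+y^p$ and $p^{-1}\log q_i(s)\equiv\vartheta(\lambda_0)y$. Define functions on $\tilde X$ by
\[ f_i=(w_i/\lambda_i')^p\,\bigl(\beta_i-c(\lambda_i)\bigr),\qquad f_a=\sum a_if_i. \]
If $\tilde z\in\tilde X$ lies above $z$, we conclude that, up to a factor in $\bF_p^\times$,
\[ \bigl(p^{-1}\log q_i(s)\bigr)^p\equiv w_i(\tilde z)^p\,\delta(t(s))+f_i(\tilde z). \]
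Substitute this in \eqref{eq:logs} and eliminate $\delta(t(s))$. We find that $\tilde z$ is a zero of
\[ G=f_a/w_a^p-f_b/w_b^p \]
for one of the finitely many independent pairs $a,b\in\bF_p^4$.

By \eqref{eq:c} and the formula for $\beta_i'$, we have $f_i'=t^{p-1}w_i^p-w_i$. Therefore $G'=w_b^{1-p}-w_a^{1-p}$. This is non-zero, because $w_a/w_b\notin\bF_p$ by Lemma~\ref{lem:indep}. So $G$ has finitely many zeros.
\end{proof}

\subsection{Discs with one supersingular pair}

The next result replaces Lemma~\ref{lem:degree} when only one pair has multiplicative parameters.

\begin{proposition}\label{prop:mixed}
Suppose that $E_3,E_4$ are supersingular on $D_z$ and that $E_1,E_2$ are not. If $s\in D_z$ is modular and $u$ is a monomial with $u(s)\in\mu_{p^\infty}$, then the order of $u(s)$ is bounded in terms of $z$.
\end{proposition}

\begin{proof}
Suppose that there are pairs $(s_n,u_n)$ for which the order of $\zeta_n=u_n(s_n)$ tends to infinity. Since $|\zeta_n-1|\leq\max(|p|,|t(s_n)|)$, we have $|t(s_n)|\to1$. We pass to a limit of the $s_n$, at which all four curves are ordinary, and contradict Lemma~\ref{lem:indep}.

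\smallskip
\emph{Step 1: the limit point.}
Fix a non-principal ultrafilter on the indices; limits and ``almost all'' refer to it. Let $\Omega$ be the ring of bounded sequences in $\bC_p$, modulo those whose absolute values have limit $0$. It is a complete algebraically closed valued field. Denote its residue field by $\kappa$.

For $\phi\in\Wt[1/p]$, the limit of $|\phi(s_n)|$ is the Gauss norm of $\phi$, which is its supremum on $D_z$. So $(s_n)$ defines a point $s^*\in\cX(\cO_\Omega)$ which reduces to a generic point of $\cX_k$, and $k(\cX_k)\subset\kappa$. For $i=1,2$, the sequence $(q_i'/q_i)(s_n)$ reduces to a solution $w_i\in\kappa$ of \eqref{eq:kummer}.

We use the coordinate $y=t-t(s_n)$ near $s_n$, and $y=t-t(s^*)$ near $s^*$. Write
\[ u_n/\zeta_n=1+\omega_ny+\cdots\in\cO_{\bC_p}[\![y]\!]. \]
The element $\omega=(\omega_n)$ of $\Omega$ reduces to a non-trivial $\bF_p$-linear combination $\bar\omega$ of $w_1$ and $w_2$. In particular, $|\omega|=1$.

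The point $s^*$ is defined over a copy of $W(\overline{k(\cX_k)})$ in $\cO_\Omega$. To obtain it, adjoin compatible $p$-power roots of $t(s^*)$ to $K_0$ and take the integers of the completed maximal unramified extension. The curves $E_3$ and $E_4$ are ordinary at $s^*$, so they have Serre--Tate parameters $q_3,q_4\in\cO_\Omega[\![y]\!]^\times$ there. For $i=3,4$, put
\[ L_i(y)=\log\bigl(q_i(y)/q_i(0)\bigr). \]
By (S3), $L_i'$ is a unit of $\cO_\Omega[\![y]\!]$ and $L_i'(0)$ reduces to a solution $w_i$ of \eqref{eq:kummer}. Put $g_i=w_i/\bar\omega$. By Lemma~\ref{lem:indep},
\begin{equation}\label{eq:g}
1,\ g_3,\ g_4\ \text{ are linearly independent over }\bF_p.
\end{equation}

\smallskip
\emph{Step 2: nearby conjugates.}
Let $m=m(z)$ and $\xi\in\mu_{p^\infty}$. Choose $\xi_0\in\mu_{p^\infty}$ with $\xi_0^{m!}=\xi$, and $\rho$ with $|\xi_0-1|<\rho<1$. For almost all $n$ we have $|\omega_n|>\rho$ and $\rho|\omega_n|>|\xi_0-1|$. Then $u_n$ maps the disc $|y|\leq\rho$ bijectively onto a disc of radius $\rho|\omega_n|$, multiplying distances by $|\omega_n|$. The same is true around every conjugate of $s_n$ over $K_0$.

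For almost all $n$ there is $\sigma\in\Gal(\overline{K_0}/K_0)$ which fixes $\xi_0$ and sends $\zeta_n$ to $\xi_0\zeta_n$. Each $\sigma^as_n$ is then within distance $\rho$ of a solution of $u_n=\zeta_n$. There are at most $m$ solutions, so two of $s_n,\sigma s_n,\dots,\sigma^ms_n$ are within distance $\rho$ of each other. Hence $\sigma^{m!}s_n$ is within distance $\rho$ of $s_n$.

At this conjugate, $u_n$ takes the value $\xi\zeta_n$. Its $y$-coordinates, as $n$ varies, therefore define an element $y_\xi\in\Omega$ with
\begin{equation}\label{eq:y}
|\omega y_\xi-(\xi-1)|\leq|\xi-1|^2.
\end{equation}

\smallskip
\emph{Step 3: a bilinear relation.}
Let $i\in\{3,4\}$. The Gauss--Manin connection identifies the de Rham cohomology of each fibre of $E_i$ over $D_z$ with $H^1_{\rm cris}(E_{i,z}/W)\otimes\bC_p$, and an isogeny between fibres acts through its reduction (\cite{BO,Ogus}; see \cite[\S3.2.1]{DOP}). The Hodge line gives an analytic map $\pi_i\colon D_z\to\bP^1$ over $K_0$, which is a ratio of independent solutions of the pullback of \eqref{eq:hyp}. The isogeny at $s_n$ gives
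\begin{equation}\label{eq:pi}
\pi_4(s_n)=\gamma_n\pi_3(s_n),\qquad\gamma_n\in\PGL_2(K_0).
\end{equation}
This equation is defined over $K_0$, so it holds at all conjugates of $s_n$.

To take its limit we need a uniform bound. Consider the solutions $Y_{i,0}=1+O(y^2)$ and $Y_{i,1}=y+O(y^2)$ of $Y''+I_iY=0$ around a variable point. The coefficient $P_r$ of $y^r$ in either one is a polynomial over $\bQ$ in $I_i$ and its derivatives. Choose $f\in\Wt\setminus p\Wt$ with $fI_i\in\Wt$. Then $f^rP_r\in\Wt[1/p]$.

By (S2), the functions $(L_i')^{-1/2}$ and $L_i\cdot(L_i')^{-1/2}$ are solutions around $s^*$. They have integral initial values and Wronskian $1$. It follows that $|P_r(s^*)|\leq r$ for $r\geq1$. By the description of the Gauss norm in Step~1,
\[ |P_r(s_n)|\leq r\,|f(s_n)|^{-r}. \]
Since $|f(s_n)|\to1$, the series around $s_n$ converge on any fixed disc $|y|\leq\rho<1$, uniformly for almost all $n$. Their values thus define the values of the series around $s^*$.

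On such a disc, \eqref{eq:pi} is a non-zero bilinear relation between $(Y_{3,0},Y_{3,1})$ and $(Y_{4,0},Y_{4,1})$. Scale it so that its largest coefficient has absolute value $1$, and pass to $\Omega$. We obtain $b_0,b_3,b_4,b\in\Omega$, not all zero, such that
\begin{equation}\label{eq:bilinear}
b_0+b_3L_3(y_\xi)+b_4L_4(y_\xi)+bL_3(y_\xi)L_4(y_\xi)=0\qquad\text{for all }\xi\in\mu_{p^\infty}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Taking $\xi=1$ gives $b_0=0$. Now let $\xi=1+\varpi$ have order $p^{r+1}$, with $r\geq0$. By \eqref{eq:y}, $q_i(y_\xi)/q_i(0)=1+\tilde g_i\varpi$, where $\tilde g_i$ reduces to $g_i$. In the series for $\log(1+\varpi)$, the largest terms are exactly those of degrees $p^r$ and $p^{r+1}$. Their ratio reduces to $-1$, since $\log\xi=0$. Hence
\[ p^r\varpi^{-p^r}L_i(y_\xi)\quad\text{reduces to}\quad(g_i-g_i^p)^{p^r}, \]
which is non-zero by \eqref{eq:g}. As $|\varpi|^{p^r}=|p|^{1/(p-1)}$, we see that $|L_i(y_\xi)|\to\infty$ with $r$. So $b=0$ in \eqref{eq:bilinear}.

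It follows that $L_4(y_\xi)/L_3(y_\xi)$ is independent of $\xi\neq1$. Comparing $r=0$ and $r=1$ shows that $\alpha=(g_4-g_4^p)/(g_3-g_3^p)$ lies in $\bF_p$. Then $g_4-\alpha g_3$ equals its own $p$-th power, contrary to \eqref{eq:g}.
\end{proof}

\subsection{Proof of Theorem~\ref{teo:count}}

By Proposition~\ref{prop:discs}, it is enough to count points in one disc $D_z$ on which one of the pairs, say $E_1,E_2$, is not supersingular. By Lemma~\ref{lem:relation}, a modular point $s$ of level $(M,N)$ satisfies $u(s)\in\mu_{p^\infty}$ for one of $O(d(M))$ monomials $u$. The order of $u(s)$ is bounded, by Lemma~\ref{lem:degree} or Proposition~\ref{prop:mixed}. Each monomial takes each value at most $m(z)$ times. \qed

\section{Proving Theorem~\ref{teo:level}}\label{sec:level}

\subsection{Rates of approach to the boundary}

\begin{lemma}\label{lem:linear}
Let $\Lambda\colon\bZ^n\to\bC$ be additive and let $T\geq2$. The numbers $\log|\Lambda(a)|$, for $a\in\bZ^n$ with $\|a\|_\infty\leq T$ and $\Lambda(a)\neq0$, are covered by $n$ intervals of length $\log(n\cdot n!\,T^n)$.
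\end{lemma}

\begin{proof}
Otherwise there are such vectors $a_0,\dots,a_n$ with $|\Lambda(a_i)|>n\cdot n!\,T^n|\Lambda(a_{i+1})|$ for all $i<n$. By Cramer's rule, they satisfy a non-trivial integer relation with coefficients at most $n!\,T^n$. After applying $\Lambda$, its first non-zero term is larger than the sum of the others, which is absurd.
\end{proof}

\begin{proposition}\label{prop:scales}
Let $T\geq2$. The values of $\log^+|x_1|$ at the modular points of $C(\bC)$ with $M,N\leq T$ are covered by $O(1)$ intervals of length $O(\log T)$.
\end{proposition}

\begin{proof}
It suffices to consider points $s$ in a small disc around a pole of $j_1$ on $X$, with coordinate $t$. Let $\nu_i\geq0$ be the order of the pole of $j_i$ there, and write $t=e^{2\pi i\theta}$ with $0\leq\re\theta<1$. We can choose
\[ \tau_i=\nu_i\theta+\phi_i(t), \]
with $\phi_i$ holomorphic at $0$. Then $\re\tau_i\ll1$ and $\im\tau_i\gg1$.

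At $s$ we have $\tau_2=(a\tau_1+b)/(c\tau_1+d)$ for an integer matrix of determinant $M$. Its entries are $T^{O(1)}$. Indeed, if $c=0$, then $ad=M$ and $b=d\re\tau_2-a\re\tau_1$. If $c\neq0$, the identity $|c\tau_1+d|^2\im\tau_2=M\im\tau_1$ bounds $\tau_1$, $\tau_2$ and $c\tau_1+d$, and hence $a\tau_1+b$.

Put $Q(Z)=Z_2(cZ_1+d)-(aZ_1+b)$, and define $\tilde Q(Z)$ in the same way from the second isogeny, using $Z_3,Z_4$. The polynomials $Q(Z+\theta\nu)$ and $\tilde Q(Z+\theta\nu)$ are coprime in $\bQ[Z,\theta]$. If one of them is independent of $\theta$, let $R(Z)$ be that one. Otherwise let $R(Z)$ be their resultant in $\theta$. Then $R$ is non-zero, of bounded degree, with integer coefficients of size $T^{O(1)}$, and it is invariant under translation by multiples of $\nu$. So the function
\[ R(\phi(t))=R(\tau_1,\dots,\tau_4) \]
vanishes at $s$ but, by Lemma~\ref{lem:monodromy}, not identically.

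The polynomials of bounded degree in the $\phi_i$ form a fixed finite-dimensional space. It has a basis $g_\alpha=t^{o_\alpha}(1+O(t))$ with distinct orders $o_\alpha$. Thus $R(\phi)=\sum\Lambda_\alpha(R)g_\alpha$, for fixed linear forms $\Lambda_\alpha$ in the coefficients of $R$. At $s$, the two largest terms of this sum are non-zero and of comparable size. Hence, for some $\alpha\neq\beta$,
\[ (o_\beta-o_\alpha)\log|t(s)|=\log|\Lambda_\alpha(R)|-\log|\Lambda_\beta(R)|+O(1). \]
Since $\log|x_1|=-\nu_1\log|t|+O(1)$, Lemma~\ref{lem:linear} completes the proof.
\end{proof}

\subsection{Reductions}

Let $s=(x_1,\dots,x_4)\in C$ be modular of level $(M,N)$. Put $L=\bQ(s)$, $e=[L:\bQ]$, $h=h(x_1)$ and $\Delta=\max(M,N)$. By symmetry it is enough to treat $M$. We may assume that $M$ is large and that $e\leq M^{1/100}$, since otherwise there is nothing to prove.

By \cite[Thm.~1.4]{GR}, two geometrically isogenous elliptic curves over a field of degree $e$ are related by an isogeny of degree at most
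\[ 10^7e^2\bigl(\max(h_F,985)+4\log e\bigr)^2, \]
where $h_F$ is the Faltings height of one of them. Our cyclic isogenies have minimal degree, as the curves do not have CM. Moreover $h_F\ll1+h(j)$, and $h(x_i)\ll1+h$ on $C$. So $\Delta\ll e^4(1+h)^2$, and therefore
\begin{equation}\label{eq:large}
h\geq\Delta^{2/5}.
\end{equation}

Let $E/L$ have $j$-invariant $x_1$. It has a unique cyclic subgroup $G$ of order $M$ with $j(E/G)=x_2$. So, for every $m\mid M$, the curve $E^{(m)}=E/G[m]$ is defined over $L$. By \cite[Thm.~1.1]{Paz},
\begin{equation}\label{eq:pazuki}
|h(j(E^{(m)}))-h|\leq10+12\log m.
\end{equation}

\subsection{Local heights}

Let $\iota$ run over the embeddings $L\to\bC_\ell$, for all $\ell\leq\infty$. For finite $\ell$, put $\eta_\iota(m)=\log^+|\iota j(E^{(m)})|$. For $\ell=\infty$, put $\eta_\iota(m)=2\pi\im\tau$, where $\tau$ is a period ratio of $\iota E^{(m)}$ in the standard fundamental domain. This differs from $\log^+|\iota j(E^{(m)})|$ by $O(1)$.

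Write $\eta_\iota=\eta_\iota(1)$ and $S=\sum_\iota\eta_\iota$. Then $S\asymp eh$, and \eqref{eq:pazuki} gives
\begin{equation}\label{eq:sum}
\sum_\iota\eta_\iota(m)=S+O(e\log2m).
\end{equation}
If $\eta_\iota=0$, then $\eta_\iota(m)=0$ for all $m$, and we discard $\iota$. Otherwise $\iota E\cong\bC_\ell^\times/q^\bZ$ with $\eta_\iota=-\log|q|$. Let $c_\iota\mid M$ be the order of the intersection of $G$ with the image of the roots of unity.

Put $a=\gcd(m,c_\iota)$. Dividing by $\mu_a$ replaces $q$ by $q^a$. Dividing by the rest of $G[m]$ then extracts a root of order $m/a$. So, for finite $\ell$,
\begin{equation}\label{eq:eta}
\eta_\iota(m)=\eta_\iota\gcd(m,c_\iota)^2/m.
\end{equation}
For $\ell=\infty$, the same holds when $\eta_\iota\geq2\pi m$. When $\eta_\iota<2\pi m$, both sides are at most $m\eta_\iota=O(m^2)$.

Define $V_m=\sum_{m\mid c_\iota}\eta_\iota$. Since $\sum_{n\mid a}\varphi(n)\psi(n)=a^2$, equations \eqref{eq:sum} and \eqref{eq:eta} give
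\[ \sum_{n\mid m}\varphi(n)\psi(n)V_n=mS+O(em^3). \]
By M\"obius inversion, and because $\varphi(m)\psi(m)\gg m^2$,
\begin{equation}\label{eq:V}
V_m=S/\psi(m)+O(em).
\end{equation}

Next consider the non-archimedean $\iota$. For $c\mid M$, take $m=c$ in \eqref{eq:sum} and \eqref{eq:eta}. By \eqref{eq:large}, we get
\begin{equation}\label{eq:finite}
\sum_{\ell<\infty,\ c_\iota=c}\eta_\iota\leq2S/c.
\end{equation}
So those with $c_\iota>M^{1/3}$ contribute at most $2d(M)M^{-1/3}S$ to any $V_m$. We call the other embeddings, including the archimedean ones, \textbf{relevant}.

\begin{lemma}\label{lem:relevant}
There are $O(e)$ relevant embeddings. Each non-archimedean one satisfies $\eta_\iota\ll1$ or $c_\iota^2\eta_\iota\asymp M$.
\end{lemma}

\begin{proof}
Let $\iota$ be relevant and non-archimedean. By \eqref{eq:eta},
\[ 0<\log|\iota x_2|=c_\iota^2\eta_\iota/M\leq M^{-1/3}\eta_\iota. \]
Fix a non-zero polynomial in $\bZ[x_1,x_2]$ vanishing on $C$. Two of its terms have the same absolute value at $\iota s$. Hence
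\[ a\eta_\iota+b\log|\iota x_2|=\log|\gamma|_\ell, \]
where $(a,b)\neq(0,0)$ are bounded integers and $\gamma$ is a ratio of two of its coefficients. As $M$ is large, the left side is non-zero, so $\ell$ belongs to a fixed finite set. If $a\neq0$, then $\eta_\iota\ll1$. If $a=0$, then $\log|\iota x_2|\asymp1$.
\end{proof}

\subsection{Constraining the divisors}

Let $m\mid M$ with $m\leq M^{1/20}$, so that $\psi(m)\leq m^2\leq M^{1/10}$. By \eqref{eq:large}, \eqref{eq:V} and \eqref{eq:finite}, the relevant embeddings contribute between $S/(2\psi(m))$ and $2S/\psi(m)$ to $V_m$. So we can choose a relevant $\iota=\iota(m)$ with
\begin{equation}\label{eq:choice}
m\mid c_\iota,\qquad\frac{S}{e\psi(m)}\ll\eta_\iota\leq\frac{2S}{\psi(m)}.
\end{equation}
In particular, $\eta_\iota\gg\Delta^{3/10}$.

Apply Proposition~\ref{prop:scales} to the finitely many conjugates of $C$. The archimedean $\eta_\iota$ are then covered by $r=O(1)$ intervals of length $O(\log\Delta)$. If $\iota(m)$ is archimedean, colour $m$ by an interval containing $\eta_{\iota(m)}$. Otherwise give $m$ one further colour. We claim that, if $m$ and $m'$ have the same colour, then
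\begin{equation}\label{eq:colour}
m'\ll(em)^3.
\end{equation}

Write $\iota=\iota(m)$ and $\iota'=\iota(m')$. In the archimedean case $\eta_\iota\asymp\eta_{\iota'}$, so \eqref{eq:choice} gives $m'\leq\psi(m')\ll em^2$. In the other case, Lemma~\ref{lem:relevant}, \eqref{eq:finite} and \eqref{eq:choice} give
\[ \frac{m'^2S}{e\psi(m')}\ll c_{\iota'}^2\eta_{\iota'}\asymp c_\iota^2\eta_\iota\leq\frac{4S^2}{\eta_\iota}\ll em^2S. \]
Since $\psi(m')\ll m'^{4/3}$, the claim follows.

Let $B$ be a large constant multiple of $e$. By \eqref{eq:colour}, divisors $m,m'\in[B,M^{1/20}]$ of the same colour satisfy $m'\leq m^6$. Group the prime factors of $M$ greedily to write
\[ M=n_0n_1\cdots n_\nu,\qquad n_0<B\leq n_1\leq\dots\leq n_\nu, \]
where each $n_i$ with $i\geq1$ is a prime times an integer less than $B$.

Suppose that $\nu\geq20\cdot7^{r+1}$. The $r+2$ divisors $m_i=n_1n_2\cdots n_{7^i}$, for $0\leq i\leq r+1$, lie in $[B,M^{1/20}]$ and satisfy $m_{i+1}\geq m_i^7$. So they have distinct colours, which is impossible. Hence $\nu$ is bounded, and $M$ is the product of $\nu$ primes and an integer less than $B^{\nu+1}$. The last assertion of Theorem~\ref{teo:level} follows from the bound $d(n)\ll_\epsilon n^\epsilon$. \qed

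\section{Proving Theorems \ref{teo:main}--\ref{teo:super}}\label{sec:deduce}

\subsection{Proof of Theorems \ref{teo:main} and \ref{teo:super}}

Let $C$ be defined over $K$, and let $s\in C$ be modular. Its conjugates over $K$ are modular points of $C$ of the same level. By Theorems \ref{teo:count} and~\ref{teo:level}, the number of them which are not supersingular at $v$ is $O_\epsilon([K(s):K]^{\epsilon/2})$. If this number is at least $[K(s):K]^\epsilon$, then the degree of $s$ is bounded. By Lemma~\ref{lem:CT}, there are finitely many such $s$. This proves Theorem~\ref{teo:super}.

If $C$ has no supersingular point at $v$, the argument applies to every modular point, with $\epsilon=1$. So Conjecture~\ref{conj:four} holds for $C$. The hypothesis is unchanged by permuting the coordinates. Together with \cite[Thm.~1.1]{Pap}, as explained in the introduction, this proves Theorem~\ref{teo:main}. \qed

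\subsection{Proof of Theorem \ref{teo:field}}

In the first case of the theorem, replace $\sigma$ by $\sigma^2$. We may then assume that $\sigma^2C\neq C$, and that either $\sigma$ fixes every quadratic field pointwise or $C$ has no special point.

The set $Z=C\cap\sigma^2C$ is finite. Let $K$ be a Galois number field over which $C$ and the points of $Z$ are defined, and which contains the CM fields of the special points of $Z$. Fix equations for $C$ over $K$. By the Nullstellensatz, for large $p$, every common zero modulo $v$ of these equations and their $\sigma^2$-conjugates is the reduction of a point of $Z$.

By Chebotarev's theorem and Lemmas \ref{lem:good} and~\ref{lem:serre}, there is a good place $v$, above a large prime $p$, such that
\begin{itemize}
\item the Frobenius element of $v$ in $\Gal(K/\bQ)$ is $\sigma|_K$;
\item no non-CM coordinate of a point of $Z$ has supersingular reduction at $v$.
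\end{itemize}
Suppose that $C$ has a supersingular point at $v$. Its reduction has coordinates in $\bF_{p^2}$, so it also satisfies the $\sigma^2$-conjugate equations. It is therefore the reduction of a point of $Z$, and that point must be special. But then $p$ splits in the CM fields of its coordinates, so they have ordinary reduction. This is a contradiction, and Theorem~\ref{teo:main} applies.

Finally, suppose that $\sigma^nC=C$ for all $\sigma$. Then the Galois closure of the field of definition has a Galois group of exponent dividing $n$. For $n=4$ its degree is a power of $2$, and for $n=2$ it is a compositum of quadratic fields. This justifies the remaining assertions. \qed

\subsection{Proof of Theorem \ref{teo:density}}

Let $C$ be defined over $K$. The curve $C_{g,g'}$ with generic $g,g'$ is free. Indeed, $\PGL_2$ is doubly transitive on $\bP^1$ and the coordinates are distinct, so no modular relation can hold identically in $g,g'$.

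Spread out a Legendre cover of this generic curve over a finite \'etale cover of a dense open subscheme $U\subset\bA^8_{\cO_K}$ on which $g,g'$ are invertible. After shrinking $U$, we get a smooth projective family with finite maps $\lambda_i$, whose cusps are disjoint sections and whose $I_i$ are distinct on every fibre.

Let $p$ be large and fix $v$ above it. If an integer pair $(g,g')$ reduces into $U$ modulo $v$, it lifts to a $W$-point of the \'etale cover. Then $C_{g,g'}$ is free, since its $I_i$ are distinct, and $v$ is good for it by Lemma~\ref{lem:good}. This excludes a proportion $O(1/p)$ of the residue classes modulo $p$.

We now bound the proportion of classes for which $C_{g,g'}$ has a supersingular point. The closure of $C$ in $(\bP^1)^4$ reduces to a geometrically irreducible curve of bounded degree with non-constant coordinates. A supersingular point gives a point $z$ of this reduction, with coordinates in $\bP^1(\bF_{p^2})$, such that $gz_1$ and $g'z_3$ are supersingular. By the Weil bound there are at most $p^2+O(p)$ points with such coordinates. For $O(p)$ of them, $z_1$ or $z_3$ lies in $\bP^1(\bF_p)$.

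The group $\PGL_2(\bF_p)$ is transitive on $\bP^1(\bF_p)$ and on its complement in $\bP^1(\bF_{p^2})$. There are $p/12+O(1)$ supersingular $j$-invariants. At most $2h_p$ of them lie in $\bF_p$, where $h_p$ is the class number of $\bQ(\sqrt{-p})$ \cite{Deu}. Since $g$ and $g'$ vary independently, the proportion in question is at most
\[ (p^2+O(p))\Bigl(\frac{p/12+O(1)}{p^2-p}\Bigr)^2+O\Bigl(p\cdot\frac{h_p^2}{p^2}\Bigr)=\frac1{144}+O\Bigl(\frac{h_p^2}{p}\Bigr). \]
By \cite{BCE} and the class number formula, $\liminf h_p/\sqrt p=0$. So, for infinitely many $p$, Theorem~\ref{teo:main} applies to all pairs in at least half of the residue classes modulo $p$. By the Chinese remainder theorem, the remaining pairs have upper density at most $2^{-n}$ for every $n$. \qed

\appendix
\section{Supersingular primes}

Serre's theorem on the density of supersingular places counts them by norm. We need a version which also takes account of places of residue degree greater than $1$.

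\begin{lemma}\label{lem:serre}
Let $b\in\Qbar$ be the $j$-invariant of a non-CM curve. The primes $p$ such that $b$ has supersingular reduction at some place above $p$ have density zero.
\end{lemma}

\begin{proof}
Let $E_1,\dots,E_r$ represent the $\Qbar$-isogeny classes of the conjugates of $b$, and let them be defined over a Galois number field $K$. Fix a prime $\ell$. Isogenies between non-CM curves are unique up to scalars, so $\bP(V_\ell E_i)$ depends only on the isogeny class. Hence $\Gal(\Qbar/\bQ)$ acts on the disjoint union of these projective lines, through a homomorphism to $\PGL_2(\bQ_\ell)^r\rtimes S_r$ which is unramified almost everywhere. Its image is open, by the theorems of Serre \cite{Ser} and Faltings \cite{Fal} and Goursat's lemma.

If $p$ is a large prime as in the statement, then the $12[K:\bQ]$-th power of a Frobenius element at $p$ acts trivially on one of the lines. The elements with this property form a closed, conjugation-invariant set. It meets each coset of $\PGL_2^r$ in a proper algebraic subset, so it has Haar measure zero. Chebotarev's theorem gives the result.
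\end{proof}

\begin{thebibliography}{ADEF26}

\bibitem[And92]{And92} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compos. Math. \textbf{82} (1992).

\bibitem[And98]{And98} Y. Andr\'e, \emph{Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire}, J. Reine Angew. Math. \textbf{505} (1998).

\bibitem[ADEF26]{ADEF} V. Aslanyan, G. A. Dill, S. Eterovi\'c and G. Fowler, \emph{Generic Zilber--Pink for Shimura varieties}, arXiv:2612.22702.

\bibitem[BCE50]{BCE} P. T. Bateman, S. Chowla and P. Erd\H{o}s, \emph{Remarks on the size of $L(1,\chi)$}, Publ. Math. Debrecen \textbf{1} (1950).

\bibitem[BO83]{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. \textbf{72} (1983).

\bibitem[BiP11]{BiPa} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. \textbf{173} (2011).

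\bibitem[Bui96]{Bui} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996).

\bibitem[BuP09]{BP} A. Buium and B. Poonen, \emph{Independence of points on elliptic curves arising from special points on modular and Shimura curves, II: local results}, Compos. Math. \textbf{145} (2009).

\bibitem[CT13]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013).

\bibitem[Col87]{Col} R. Coleman, \emph{Ramified torsion points on curves}, Duke Math. J. \textbf{54} (1987).

\bibitem[DO25]{DO} C. Daw and M. Orr, \emph{Zilber--Pink in a product of modular curves assuming multiplicative degeneration}, Duke Math. J. \textbf{174} (2025).

\bibitem[DOP25]{DOP} C. Daw, M. Orr and G. Papas, \emph{Some new cases of Zilber--Pink in $Y(1)^3$}, arXiv preprint, October 2025.

\bibitem[Deu41]{Deu} M. Deuring, \emph{Die Typen der Multiplikatorenringe elliptischer Funktionenk\"orper}, Abh. Math. Sem. Hamburg \textbf{14} (1941).

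\bibitem[Dog25]{Dog} N. Dogra, \emph{$p$-adic approaches to unlikely intersections}, arXiv:2504.10611.

\bibitem[DP26]{DP} N. Dogra and S. Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.

\bibitem[Fal83]{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem[GR14]{GR} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem[HP12]{HP12} P. Habegger and J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. \textbf{148} (2012).

\bibitem[Kat73]{KatzMF} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. \textbf{350}, Springer, 1973.

\bibitem[Kat81]{KatzST} N. Katz, \emph{Serre--Tate local moduli}, in Lecture Notes in Math. \textbf{868}, Springer, 1981.

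\bibitem[Ogu84]{Ogus} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II}, Duke Math. J. \textbf{51} (1984).

\bibitem[Pap24]{PapBeyond} G. Papas, \emph{Zilber--Pink in $Y(1)^n$: beyond multiplicative degeneration}, arXiv:2402.09487.

\bibitem[Pap26]{Pap} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[Paz19]{Paz} F. Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory \textbf{15} (2019).

\bibitem[Ray83]{Ray} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. \textbf{71} (1983).

\bibitem[Ser68]{Ser} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Sil09]{Sil} J. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\end{thebibliography}

\end{document}
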